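# The odd-primary Real Brown–Peterson spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every odd prime $p$ we construct a $C_p$-equivariant $\mathbb E_2$-ring $BP_{\mu_p}$ with underlying ring $BP^{\otimes(p-1)}$ and geometric fixed points $H\mathbb F_p$, and we prove that it is unique. This answers a question of Hill, Hopkins and Ravenel. We determine the action on its homotopy groups and its Tate spectral sequence, and we prove a reduction theorem. We also show that it orients every Lubin–Tate theory with an action of $C_p$ through the stabilizer group, at every height.

## 1. Introduction

At the prime 2, the Real Brown–Peterson spectrum $BP_{\mathbb R}$ has underlying spectrum $BP$ and geometric fixed points $H\mathbb F_2$. Its applications rest on three results:

- the computation of its homotopy by Hu and Kriz [HK];
- the reduction theorem of Hill, Hopkins and Ravenel [HHR16];
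- the Real orientations of Lubin–Tate theories of Hahn and Shi [HS].

Sankar and Wilson [SW] computed the $C_p$-equivariant dual Steenrod algebra as a step toward a similar theory at odd primes. The central object of that theory was proposed in [HHR11]. We use the formulation of Hahn, Senger and Wilson [HSW, Question 5].

> **Question (Hill–Hopkins–Ravenel).** Is there a natural $C_p$-ring spectrum $BP_{\mu_p}$ whose underlying spectrum is the smash product of $p-1$ copies of $BP$, and whose geometric fixed points are $H\mathbb F_p$?

**Previous results.** Hahn, Senger and Wilson defined $\mu_p$-orientations without constructing $BP_{\mu_p}$. They produced such orientations for $E_{p-1}$ and $\mathrm{tmf}(2)$.

Hu, Kriz, Somberg and Zou completed the computation of the dual Steenrod algebra [HKSZ1]. They used it to build a Borel complete $C_p$-spectrum with geometric fixed points $H\mathbb F_p$ [HKSZ2]. Their spectrum has the differential pattern of Theorem B(2) below, and adding induced summands gives an additive candidate for $BP_{\mu_p}$. They leave the ring structure and the maps to Lubin–Tate theories as conjectures. To my knowledge, both remained open at every odd prime. The recent preprint [OAI] on the 3-primary Kervaire problem works directly with Lubin–Tate theory of height six.

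**New results.** Let $p$ be odd and $G=C_p=\langle\gamma\rangle$. Write $\mathrm{tr}(x)=\sum_a\gamma^ax$, $N(x)=\prod_a\gamma^ax$ and $w_i=2p^i-2$. An *$\mathbb E_2$-$G$-ring* is an $\mathbb E_2$-algebra in $p$-local genuine $G$-spectra. We write $\Phi$ for geometric fixed points and $\pi_*$ for underlying homotopy groups.

**Theorem A.** There is an $\mathbb E_2$-$G$-ring $R=BP_{\mu_p}$ whose underlying homotopy ring spectrum is $BP^{\otimes(p-1)}$ and for which $\Phi R\simeq H\mathbb F_p$. Any two $\mathbb E_2$-$G$-rings with these properties are equivalent.

**Theorem B.**

1. As a ring with $G$-action,
$$\pi_*R=\mathbb Z_{(p)}[\gamma^ar_i: i\ge1,\ 0\le a<p]/(\mathrm{tr}\,r_i),\qquad |r_i|=w_i.$$
2. The Tate spectral sequence of $R$ has
$$E_2=\mathbb F_p[b^{\pm1}]\otimes\bigotimes_{i\ge1}\Lambda(e_i)\otimes\mathbb F_p[\nu_i].$$
Here $b,e_i,\nu_i$ lie in stems $2,\ 2p^{i-1}-1,\ w_i$. Up to units, $e_i$ and $\nu_i$ are the Tate cohomology classes of $r_i$ and $N(r_i)$. Up to nonzero scalars, the differentials are generated by
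$$d_{w_i+1}\big(b^{p^{i-1}}\big)=e_i,\qquad d_{(p-1)w_i+1}\big(e_i\,b^{(p-1)p^{i-1}}\big)=\nu_i .$$
3. $R$ is cofree. Equivalently, $R^{tG}\simeq H\mathbb F_p$.
4. For $n\ge0$ there is an $R$-module $R\langle n\rangle$ under $R$ with $\pi_*R\langle n\rangle=\pi_*R/(\gamma^ar_i:i>n)$. Additively, $\pi_*\Phi R\langle n\rangle\cong\mathbb F_p[b^{p^n}]$. Moreover $R\langle0\rangle\simeq H\underline{\mathbb Z}_{(p)}$.

**Theorem C.** There is a map of $\mathbb E_2$-$G$-rings $BP_{\mu_p}\to E$ in each of the following cases.

1. $E$ is a $\mu_p$-oriented $\mathbb E_2$-$G$-ring with $\pi_{\mathrm{odd}}E=0$.
2. $E$ is the cofree Lubin–Tate theory of a finite height formal group $\mathbb G$ over a perfect field $k$ of characteristic $p$, and $G\subset\mathrm{Aut}_k(\mathbb G)$.

Part (1) answers [HSW, Question 6] for even $\mathbb E_2$-rings. In part (2) the height is $n(p-1)$ for some $n$, and every $n\geq 1$ occurs. As an application we deduce that $E^{hC_p}$ is $2p^{n+1}$-periodic (Corollary 7.2). We do not prove that $R$ is itself $\mu_p$-oriented, or that the modules $R\langle n\rangle$ are rings.

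**The idea.** Attaching one equivariant $\mathbb E_2$-cell to the sphere already gives geometric fixed points $H\mathbb F_p$, by the Hopkins–Mahowald theorem. We then kill the odd underlying homotopy groups with *free* $\mathbb E_2$-cells, which $\Phi$ does not see. If this is done minimally, Tate cohomology forces the result to be $BP^{\otimes(p-1)}$.

Killing odd homotopy is Priddy's construction of $BP$ [Pr]; see [Ba] and [Wi] for an $\mathbb E_\infty$ version and a Real version. Our first attaching map is a form of the class $\alpha_1^{\mu_p}$ studied by Wilson and by Hill (see [HSW, §1]). The proofs do not use [SW], [HKSZ1] or [HKSZ2].

## 2. Conventions and standard facts

Everything is $p$-local, and $\mathbb Z$ means $\mathbb Z_{(p)}$. An abelian group also denotes its Eilenberg–Mac Lane spectrum. The symbol $\doteq$ means equality up to a nonzero scalar in $\mathbb F_p$.

A *Borel spectrum* is a spectrum with $G$-action. The functors $\pi_*$, $H_*=H_*(-;\mathbb Z)$, $BP_*$ and $\tau_{\ge w}$ are always applied to underlying Borel spectra. The underlying spectrum functor and $\Phi$ are symmetric monoidal, preserve colimits, and jointly detect equivalences. The natural map $\Phi M\to M^{tG}$ is lax symmetric monoidal. It is an equivalence exactly when $M$ is cofree.

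The Tate spectral sequence is that of the filtration $(\tau_{\ge w}M)^{tG}$, which is complete [NS, I.2.6]. It is multiplicative when $M$ is a ring. A class in $\hat H^{w-m}(G;\pi_wM)$ has *stem* $m$ and *level* $w$. The differential $d_r$ lowers stem by one and raises level by $r-1$. Put
$$K=\mathbb Z^{tG},\qquad K_*=\mathbb F_p[b^{\pm1}],\qquad |b|=2.$$

### Lattices

The ring $\mathbb Z[G]$ is local with maximal ideal $\mathfrak n=(p,\gamma-1)$. Let $L=\mathbb Z[G]/(\mathrm{tr}\,1)$. This is a discrete valuation ring with uniformizer $\gamma-1$. A *lattice* is a $\mathbb Z[G]$-module which is finite free over $\mathbb Z$. We call it *free* if it is free over $\mathbb Z[G]$. Write $\hat H(M)=\pi_*M^{tG}$.

**(L1)** Every lattice is a sum of copies of the self-dual lattices $\mathbb Z$, $L$ and $\mathbb Z[G]$ (Diederichsen–Reiner [CR, §34]). Their Tate cohomologies are $K_*$, $\Sigma K_*$ and $0$. By duality, a free sublattice with torsion-free quotient is a direct summand.

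**(L2)** For lattices, $\hat H(M)\otimes_{K_*}\hat H(M')\cong\hat H(M\otimes M')$. This is clear for $M=\mathbb Z$ and $M=\mathbb Z[G]$, and follows for $L$ by the five lemma.

**(L3)** We have $\hat H(\mathrm{Sym}\,L)=K_*[N]\otimes\Lambda(e)$. Here $e\in\hat H(L)$ is odd, and $N\in\mathrm{Sym}^pL$ is the norm of a generator. In particular $\mathrm{Sym}^jL$ is free for $1<j<p$.

Indeed, the monomial basis gives $\hat H(\mathrm{Sym}\,\mathbb Z[G])=K_*[N]$. The ring $\mathrm{Sym}\,L$ is the quotient of $\mathrm{Sym}\,\mathbb Z[G]$ by a nonzerodivisor which is a trace, and a trace acts by zero on Tate cohomology.

**(L4)** For $j<p$, the module $\hat H(\Lambda^jL)$ has rank one and is generated by $e^j$. Indeed, $\Lambda^jL$ is a split quotient of $L^{\otimes j}$ of rank prime to $p$.

Let $X^j$ be the $j$-skeleton of the usual model of $\widetilde{EG}$, which is obtained from $S^0$ by attaching one free cell in each positive dimension. Then $\Phi X^j=S^0$. For $j$ odd, the underlying spectrum of $X^j$ is a wedge of $j$-spheres with $H_j\cong L$.

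### $\mathbb E_2$-algebras

Write $\mathrm{Free}(Y)=\bigoplus_j D_jY$ for the free $\mathbb E_2$-algebra. For $f:Y\to A$, let $A/\!/f$ be the pushout of $\mathbb S\leftarrow\mathrm{Free}(Y)\to A$, where the left map is zero on $Y$. A map out of $A$ extends over $A/\!/f$ exactly when it kills $f$.

**(E1)** Suppose that $A$ is connective of finite type with $\pi_0A=\mathbb Z$, and that $Y$ is a finite wedge of $m$-spheres with $m\ge1$. Then $A/\!/f$ has finite type. The cofiber of $A\to A/\!/f$ is $m$-connected, and its $\pi_{m+1}$ is $\pi_mY$, with boundary map $f_*$. This follows from the cell attachment filtration, whose associated graded is $A\sqcup\mathrm{Free}(\Sigma Y)$ [GKR].

**(E2)** Let $\cot A$ denote the derived indecomposables of an augmented $\mathbb E_2$-algebra in a presentably symmetric monoidal stable $\infty$-category. The functor $\cot$ preserves colimits, and $\cot\mathrm{Free}(Y)=Y$. The double bar construction is $B^2A\simeq\mathbb 1\oplus\Sigma^2\cot A$. Under this equivalence, the natural map from the augmentation ideal to $\cot A$ is the double suspension. Also, $B\,\mathrm{Free}(Y)$ is the free $\mathbb E_1$-algebra on $\Sigma Y$. See [BM], [Fr] and [Lu, §5.2].

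**(E3)** $\mathbb S/\!/p\simeq\mathbb F_p$ (Hopkins–Mahowald; see [MNN, Theorem 4.18]).

**(E4)** For $q\ge1$ we have $D_jS^{2q-1}=0$ when $1<j<p$. The mod $p$ homology of $D_pS^{2q-1}$ has a basis $\xi,\beta\xi$, in degrees $2pq-1$ and $2pq-2$. In the free $\mathbb E_\infty$-algebra, $\xi$ maps to a unit multiple of the Dyer–Lashof operation $Q^q$ on the generator (F. Cohen [CLM, III]).

**(E5)** Let $A$ be an $\mathbb E_2$-ring with $\pi_*A$ polynomial over $\mathbb Z$ on generators of positive even degree. Let $Q$ be the module of indecomposables. Then the $\mathbb E_1$-$\mathbb Z$-algebra $\mathbb Z\otimes_A\mathbb Z$ has homotopy ring $\Lambda(\sigma Q)$, naturally in $A$.

Indeed, the multiplicative bar spectral sequence starts from $\Lambda(\sigma Q)$. This is generated in filtration one, so the spectral sequence collapses. A square $(\sigma x)^2$ has positive even degree and filtration at most one, so it vanishes.

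## 3. The construction

The element $p-[G]\in\pi_0^G\mathbb S$ has underlying degree $0$ and geometric degree $p$. We extend it over the skeleta $X^j$. The obstruction to passing from $X^j$ to $X^{j+1}$ lies in $\pi_j\mathbb S$. For $j=0$ it is the underlying degree, and for $0<j<2p-3$ the group is zero. So we may choose an extension
$$\alpha:X^{2p-3}\to\mathbb S,\qquad \Phi\alpha=p .$$

Set $R_0=\mathbb S/\!/\alpha$. For $d=2,4,6,\dots$, choose a minimal set of generators of the $\mathbb Z[G]$-module $\pi_{d-1}R_{d-2}$. This gives a surjection from a free lattice,
$$V_d\to\pi_{d-1}R_{d-2},\qquad\text{with kernel contained in }\mathfrak nV_d.$$
Represent it by $f_d:\bigvee G_+\wedge S^{d-1}\to R_{d-2}$, and define
$$R_d=R_{d-2}/\!/f_d,\qquad R=\operatorname{colim}_d R_d .$$

**Proposition 3.1.**

(a) $\Phi R\simeq\mathbb F_p$. The underlying spectrum of $R$ is connective of finite type, with $\pi_0R=\mathbb Z$ and $\pi_{\rm odd}R=0$.

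(b) Let $E$ be an $\mathbb E_2$-$G$-ring with $\pi_{\rm odd}E=0$. The following are equivalent: $\alpha$ is null in $E$; there is a map of $\mathbb E_2$-$G$-rings $R\to E$; there is a unital map of $G$-spectra $R\to E$.

*Proof.* The source of each $f_d$ has zero geometric fixed points. So (a) follows from (E3) and (E1). Every map $G_+\wedge S^{d-1}\to E$ with $d$ even is null, and $\alpha$ is null in $R$. This gives (b). ∎

**Proposition 3.2.** The rings $\pi_*R$ and $H_*R$ are polynomial over $\mathbb Z$ on generators of positive even degree.

*Proof.* This is a nonequivariant statement. We use only that $R$ is built from $\mathbb S$ by $\mathbb E_2$-cells of positive even dimension, has finite type, and has even homotopy.

Choose generators $a_j\in\pi_{2n_j}R$ of $\pi_{>0}R$, finitely many in each degree. Put
$$Z_j=\Omega^\infty\Sigma^{2n_j+2}MU,\qquad Z=BSU\times\prod_jZ_j .$$
By Wilson's theorem [WS, RW], the homology of $\Omega^\infty\Sigma^{2n}MU$ is polynomial on even generators for every $n>0$. Hence $Z$ is obtained from the wedge of bottom cells $\bigvee S^{2n_j+2}$ by attaching even cells of dimension at least 4.

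Let $W$ be the Thom spectrum of $\Omega^2Z\to\Omega^2BSU=BU$, so that
$$W=MU\otimes\Sigma^\infty_+\prod_j\Omega^2Z_j.$$
Both $\pi_*W$ and $H_*W$ are polynomial on even generators.

The functor $\Omega^2$ is an equivalence from 2-connected pointed spaces to connected $\mathbb E_2$-spaces, and the Thom spectrum functor preserves colimits of $\mathbb E_2$-algebras (compare [CM]). So $W$ is obtained from $\mathrm{Free}(\bigvee S^{2n_j})$ by attaching even $\mathbb E_2$-cells. Since $\pi_{\rm odd}R=0$, the classes $a_j$ extend to an $\mathbb E_2$-map $W\to R$.

This map is surjective on homotopy, so its fiber has even homotopy. Since $R$ has even cells, the map has an $\mathbb E_2$-section. Thus $\pi_*R$ and $H_*R$ are retracts of connected graded polynomial rings of finite type.

Such a retract is polynomial. Indeed, a basis of its indecomposables extends to a basis of the indecomposables of the larger ring. So lifts of that basis generate the retract and are algebraically independent. ∎

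Let $Q_d$ and $Q^\pi_d$ be the lattices of indecomposables of degree $d$ in $H_*R$ and $\pi_*R$. Truncation gives a map of Borel $\mathbb E_2$-rings $R\to\mathbb Z$, which augments the $\mathbb Z$-algebra $\mathbb Z\otimes R$. Put $C_d=\pi_d\cot(\mathbb Z\otimes R)$.

**Lemma 3.3.**

(a) $C_d=0$ unless $d$ is even and positive. In that case there is a surjection $C_d\to V_d$, whose kernel is $L$ if $d=w_1$ and zero otherwise. The composite $\pi_dR\to Q_d\to C_d\to V_d$ has image in $\mathfrak nV_d$.

(b) There is a connected graded polynomial $\mathbb Z$-algebra $P$ with $G$-action such that $P^{d+2}=C_d^\vee$ for $d+2>0$. Its projection to indecomposables is the dual of $Q_d\to C_d$. In particular, $Q_d\to C_d$ is injective with torsion-free cokernel.

*Proof.* (a) By (E2), $\cot(\mathbb Z\otimes R)$ is built from $\Sigma^{w_1}L$ and the $\Sigma^dV_d$, all of which lie in even degrees. This describes $C_d$. By (E1) and naturality, the composite is the first map in the exact sequence
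$$\pi_dR=\pi_dR_d\to V_d\to\pi_{d-1}R_{d-2}.$$

(b) Let $A=\mathbb Z\otimes R$, and let $P$ be the homotopy ring of its $\mathbb E_2$-Koszul dual
$$\mathrm{Hom}_{\mathbb Z}(B^2A,\mathbb Z)=\mathrm{End}_{BA}(\mathbb Z),$$
graded cohomologically. It is commutative, and (E2) identifies it additively.

By (E5), $\pi_*BA=\Lambda(\sigma Q)$. The multiplicative spectral sequence
$$\mathrm{Ext}_{\Lambda(\sigma Q)}(\mathbb Z,\mathbb Z)=\mathrm{Sym}\big((\sigma^2Q)^\vee\big)\Longrightarrow P$$
is even, so it collapses. Hence $P$ is polynomial. Its projection to indecomposables is the edge map, which is dual to the double suspension. ∎

## 4. Proofs of Theorem A and Theorem C(1)

Let $v_i\in BP_*$ be the Hazewinkel generators, and let $\ell_i\in H_*BP$ be the coefficients of the logarithm. The group $G$ acts trivially on $BP$.

By Proposition 3.2, $BP_*R$ is polynomial over $BP_*$ on lifts of generators of $H_*R$. Since $R$ is complex orientable, $BP_*R$ is also polynomial over $\pi_*R$ on lifts of the $\ell_i$. Let $U_d$ be its lattice of indecomposables over $\mathbb Z$. If $d$ is not one of the $w_i$, then $Q_d^\pi\cong U_d\cong Q_d$. If $d=w_i$, there are equivariant exact sequences
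$$0\to\mathbb Zv_i\to U_d\to Q_d\to0,\qquad 0\to Q^\pi_d\to U_d\to\mathbb Z\ell_i\to0, \tag{4.1}$$
and $v_i\in U_d$ maps to $p\ell_i$.

**Proposition 4.1.** We have $Q_d\cong L$ if $d=w_i$ for some $i\geq 1$, and $Q_d=0$ otherwise. There are classes $x_i\in BP_{w_i}R$ such that
$$\mathrm{tr}\,x_i=v_i,\qquad BP_*R=\mathbb Z[\gamma^ax_i:i\ge1,\ 0\le a<p].$$

*Proof.* Fix an even $d>0$, and assume all the statements in degrees less than $d$. Let $m$ be the number of $j\geq 1$ with $w_j<d$. Thus $d\le w_{m+1}$.

*Step 1: up to a free summand, $Q_d$ is as claimed.* If $m=0$, then $Q_d=C_d$ by Lemma 3.3(b), and Lemma 3.3(a) applies. So let $m\ge1$.

For $1\le j\le m$, let $P_j\subset P$ be the subring generated in degrees at most $2p^j$. We claim:

> $\hat H(P_j)$ is free over a polynomial ring $K_*[c_j]$ on two generators, of $P$-degrees $0$ and $2p$. Here $c_j$ is an even Tate class of $P$-degree $2p^{j+1}$.

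For $j=1$ this is (L3). Suppose it holds for some $j<m$. Filter $P_{j+1}$ by polynomial degree over $P_j$. The associated graded ring is $P_j\otimes\mathrm{Sym}\,L$. By (L2) and (L3) we obtain a multiplicative spectral sequence
$$\hat H(P_j)[N]\otimes\Lambda(e)\Longrightarrow\hat H(P_{j+1}).$$
The first differential on $e$ is the boundary map of
$$0\to P_j^{2p^{j+1}}\to P^{2p^{j+1}}\to L\to0.$$
The middle term is free by Lemma 3.3, so $e$ maps to a unit multiple of $c_j$. The class $N$ is a permanent cycle, because it is represented by the norm of a lift of a generator of $L$. The next page is therefore $(\hat H(P_j)/c_j)[N]$, and it consists of permanent cycles. This proves the claim, with $c_{j+1}$ a lift of $N$.

Now consider
$$0\to P_m^{d+2}\to P^{d+2}\to Q_d^\vee\to0 .$$
The middle term is free, and $2p<d+2\le2p^{m+1}$. So $\hat H(Q_d^\vee)$ vanishes if $d<w_{m+1}$, and is $\Sigma K_*$ if $d=w_{m+1}$. Step 1 follows from (L1).

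*Step 2: if $d=w_i$, then $v_i$ is a trace in $BP_dR$.* Let $M=BP\otimes R$. In degrees less than $d$, the groups $\pi_*M$ are even and are permutation lattices, by induction. Hence $\pi_{\rm odd}(\tau_{<d}M)^{tG}=0$. It follows that
$$\hat H^0(G;\pi_dM)\to\pi_d(\tau_{\le d}M)^{tG}$$
is injective.

The class $v_i\in\pi_d^GM$ vanishes in $\Phi M=BP\otimes\mathbb F_p$, and therefore in $M^{tG}$. So it vanishes in $\hat H^0(G;\pi_dM)$. Choose $x_i$ with $\mathrm{tr}\,x_i=v_i$.

*Step 3: $Q_d$ has no free summand.* We first show that $Q_d\to V_d/\mathfrak nV_d$ is zero. By Lemma 3.3(a), this map vanishes on the image of $\pi_dR$. That image is all of $Q_d$ unless $d=w_i$.

If $d=w_i$, then $x_i$ maps to $\ell_i$ in (4.1), because its trace maps to $p\ell_i$. So $Q_d$ is spanned by the images of $\pi_dR$ and $x_i$. The image of $x_i$ in $Q_d$ has trace zero. An element of trace zero in the free lattice $V_d$ lies in $(\gamma-1)V_d$. So the map is zero in this case too.

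A nonzero free summand of $Q_d$ would be a summand of $C_d$, by Lemma 3.3(b) and (L1). There would then be a homomorphism $\phi:C_d\to\mathbb Z[G]$ which is surjective on $Q_d$. But every homomorphism $L\to\mathbb Z[G]$ has image in $\mathfrak n$. So $\phi$ modulo $\mathfrak n$ factors through $V_d/\mathfrak nV_d$, and it vanishes on $Q_d$. This is a contradiction.

*Step 4: the generators.* If $d=w_i$, then $U_d$ now has rank $p$, and $\mathrm{tr}\,x_i=v_i$ is nonzero in $U_d/p$. Every nonzero ideal of $\mathbb F_p[G]$ contains $\mathrm{tr}\,1$. So the $p$ conjugates of $x_i$ are independent in $U_d/p$, and they form a basis of $U_d$. ∎

**Existence in Theorem A.** Choose a nonequivariant homotopy ring map $f:BP\to R$. Let $m_i\in Q_{w_i}$ be the image of $\ell_i$.

The map $R\to\mathbb F_p$ induces a $G$-invariant map from $Q_{w_i}$ to the indecomposables of the dual Steenrod algebra. This map is nonzero on $m_i$. Hence $m_i\notin(\gamma-1)Q_{w_i}$, so $m_i$ generates $Q_{w_i}\cong L$. The elements $\gamma^am_i$ with $0\le a\le p-2$ are then a $\mathbb Z$-basis.

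It follows that the product of $f,\gamma f,\dots,\gamma^{p-2}f$ is a ring map $BP^{\otimes(p-1)}\to R$ which is an isomorphism on homology. It is therefore an equivalence. ∎

We record two consequences. First, $v_i=f_*v_i$ is nonzero in $Q^\pi_{w_i}/p$. Second, the Hurewicz map $Q_d^\pi\to Q_d$ is a rational isomorphism of lattices, and for $d=w_i$ its image vanishes in the dual Steenrod algebra. So
$$L\cong Q^\pi_{w_i}\subseteq(\gamma-1)Q_{w_i}. \tag{4.2}$$

**Lemma 4.2.** Let $M$ be a $G$-spectrum with connective underlying spectrum. For $j<2p-3$, suppose that $\pi_jM$ is zero when $j$ is odd, and is a sum of copies of $\mathbb Z$ and $\mathbb Z[G]$ when $j$ is even. Then any map $X^{2p-3}\to M$ which is null on geometric fixed points is the transfer of a nonequivariant map.

*Proof.* By isotropy separation, the map comes from $\pi_0(DX^{2p-3}\otimes M)_{hG}$, where $D$ denotes the dual. The contributions to this group are subquotients of $H_s(G;L\otimes\pi_{2p-3-s}M)$. These vanish for $s>0$, because $H_s(G;L)=0$ for odd $s$. The term with $s=0$ consists of transfers. ∎

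**Uniqueness in Theorem A.** Let $R'$ be another such ring. By Lemma 4.2, and since $\pi_{2p-3}R'=0$, the map $\alpha$ is null in $R'$. So there is an $\mathbb E_2$-map $R\to R'$. It is an equivalence on $\Phi$.

The indecomposables of the polynomial ring $BP_*R'$ have rank $p$ in each degree $w_i$ and vanish in other degrees. The class $v_i$ is nonzero in them modulo $p$. By the argument of Step 4, the images of the $\gamma^ax_i$ are polynomial generators. So $R\to R'$ is a $BP$-homology isomorphism of connective spectra, and hence an underlying equivalence. ∎

**Proof of Theorem C(1).** We recall the definition from [HSW]. The space $\mathbb{CP}^\infty_{\mu_p}$ is the fiber of the multiplication map $(\mathbb{CP}^\infty)^p\to\mathbb{CP}^\infty$. Its underlying space is $K(L,2)$ and its fixed points are $BC_p$. Let $Z$ be its suspension spectrum, with bottom cell $\iota:Y=\Sigma X^1\to Z$. A $\mu_p$-orientation is a map $Z\to Y\otimes E$ whose restriction along $\iota$ is the unit.

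Let $M=DY\otimes Z$, and let $u:\mathbb S\to M$ be adjoint to $\iota$. The orientation and evaluation give a map $M\to E$. This map sends $u$ to the Euler characteristic $\chi(Y)\in\pi_0^G\mathbb S$. That element is a unit, since its two degrees are $p-1$ and $-1$.

In degrees less than $2p-3$ we have $\pi_*M=H_*M$. This is even, and $H_{2j}M\cong L\otimes(\mathrm{Sym}^{j+1}L)^\vee$. By (L1)–(L3), the hypothesis of Lemma 4.2 holds. Also $\pi_0\Phi M=\mathbb Z/p$, so $\Phi(u\alpha)=0$. Hence $u\alpha$ is a transfer, and it vanishes in $E$ because $\pi_{2p-3}E=0$. Now apply Proposition 3.1(b). ∎

## 5. The Tate spectral sequence

Put $T^w=(\tau_{\ge w}R)^{tG}$. This is a filtered $\mathbb E_2$-ring with $T^0/T^1=K$. Through $\mathbb F_p=\Phi R\to T^0$, it is also a tower of left $\mathbb F_p$-modules. The *leading term* of $z\in\pi_*T^w$ is its image $\bar z\in\pi_*(T^w/T^{w+1})$. Let $\partial:\Omega K\to T^1$ be the boundary map.

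**Lemma 5.1.** Let $w$ be even, let $0<2q\le w$, and let $z\in\pi_{2q-1}T^w$. Put $Y=\Sigma^{2q-1}X^{w-2q+1}$. There is a map of Borel spectra $r:Y\to\tau_{\ge w}R$ such that $z$ is the composite $S^{2q-1}\to Y^{tG}\to T^w$. The leading term $\bar z$ is the image of a generator of $\hat H(L)$ under $r_*:L\to\pi_wR$.

*Proof.* The cofiber of $S^{2q-1}\to Y$ is a finite free complex. So $\pi_0(DY\otimes\tau_{\ge w}R)^{tG}=\pi_{2q-1}T^w$. The spectrum $DY\otimes\tau_{\ge w}R$ is connective, so every class in this group lifts to homotopy fixed points. The last statement holds because $\mathbb Z\otimes S^{2q-1}\to\mathbb Z\otimes Y=\Sigma^wL$ is a Tate equivalence. ∎

We also write $r$ for the element $r_*(1)\in\pi_wR$, which has trace zero.

The filtered $\mathbb E_2$-structure extends $z$ to a map $D_pS^{2q-1}\to T^{pw}$. Extend this map $\mathbb F_p$-linearly and evaluate it on the classes of (E4). We obtain
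$$\xi z\in\pi_{2pq-1}T^{pw},\qquad\beta\xi z\in\pi_{2pq-2}T^{pw}.$$

**Lemma 5.2.**

(a) If $z$ maps to $\partial(b^q)$ in $T^1$, then in $T^1$ we have $\xi z\doteq\partial(b^{pq})$ and $\beta\xi z=0$.

(b) The leading term of $\xi z$ is zero. The leading term of $\beta\xi z$ is the class of $N(r)$ times a unit of $K_*$.

*Proof.* (a) The map $\partial$ is a map of nonunital $\mathbb E_2$-rings, and also of $\mathbb F_p$-modules. So we may compute in $\Omega K$. There $\beta\xi$ vanishes, because $K_*$ is even.

The ring $K$ is $\mathbb E_\infty$. The relevant map from the $\mathbb E_\infty$ extended power of $S^{2q-1}$ to $\Omega K$ is adjoint to
$$\Sigma(S^{2q-1})^{\otimes p}_{h\Sigma_p}\to(S^{2q})^{\otimes p}_{h\Sigma_p}\to K .$$
By stability of the Dyer–Lashof operations, the first map sends the suspension of $Q^q\iota_{2q-1}$ to a unit multiple of $Q^q\iota_{2q}=\iota_{2q}^p$. This is the class of the bottom cell, which maps to $b^{pq}$.

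(b) Let $A$ be the graded Borel $\mathbb E_\infty$-ring whose weight $j$ part is $\Sigma^{jw}\mathrm{Sym}^jL$. The homomorphism $r_*$ induces an $\mathbb E_2$-map from $A$ to the associated graded of $\tau_{\ge*}R$, sending weight $j$ to level $jw$. Indeed, both objects lie in the heart of the diagonal t-structure on graded spectra, where $\mathbb E_2$-algebras are graded-commutative rings.

Let $A^t$ be the weightwise Tate construction, which is a graded $K$-algebra. The generator in Lemma 5.1 gives a map
$$A'=K\otimes\mathrm{Free}(S^{2q-1})\to A^t .$$
By (E4) and (L3), this is an equivalence in weights less than $p$. In weight $p$, the source has rank two over $K$, and the target has rank one, on the even class $N$. It suffices to show that the map in weight $p$ is nonzero.

By (L2), $B(A^t)=(BA)^t$ in each weight, where the bar constructions are taken over $K$ and $\mathbb Z$ respectively. This vanishes in weight $p$, because $\Lambda^pL=0$. On the other hand, $BA'$ has rank one in weight $p$, by (E2).

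Since $A'\to A^t$ is an equivalence in lower weights, the cofiber of $BA'\to B(A^t)$ in weight $p$ is the suspension of the cofiber of $A'\to A^t$ in weight $p$. The latter cofiber therefore has rank one. The cofiber of the zero map would have rank three. ∎

The groups $\pi_*R$ lie in degrees divisible by $2p-2$. Also $pw_i+2p-2=w_{i+1}$. Hence $T^1=T^{w_1}$ and $T^{pw_i+1}=T^{w_{i+1}}$. Starting from $z_1=\partial b$, Lemma 5.2 inductively produces classes
$$z_i\in\pi_{2p^{i-1}-1}T^{w_i}\quad\text{lifting}\quad\partial\big(b^{p^{i-1}}\big).$$
Namely, $z_{i+1}$ is a unit multiple of a lift of $\xi z_i$. Let $r_i:Y_i\to\tau_{\ge w_i}R$ be the map that Lemma 5.1 gives for $z_i$.

**Proposition 5.3.** The element $r_i$ generates $Q^\pi_{w_i}$.

*Proof.* An endomorphism of $L$ is invertible exactly when it is nonzero on Tate cohomology. By (4.2), we must show that $\bar z_i$ is nonzero in $\hat H(Q^\pi_{w_i})$.

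Let $\Gamma=\mathbb Z\otimes_R\mathbb Z$. It is a Borel $\mathbb E_1$-algebra over $\mathbb Z$ through the left unit $\eta_L$. The right unit $\eta_R:\mathbb Z\to\Gamma$ is a map of rings and also of left $R$-modules. By (E5), (L2) and (L4), the Tate spectral sequence of $\Gamma$ starts from
$$K_*[y_1,y_2,\dots]/(y_1^p,y_2^p,\dots).$$
Here $y_j$ generates $\hat H(\sigma Q^\pi_{w_j})$, and has stem $0$ and level $w_j+1$. All stems are even, so the spectral sequence collapses. The same holds for every truncation of $\Gamma$.

Let $I=\tau_{\ge1}R$. Map the sequence $I\to R\to\mathbb Z$ to its base change along $R\to\mathbb Z$. This shows that $\eta_R-\eta_L$ is the composite
$$\mathbb Z\to\Sigma I\xrightarrow{\ \sigma\ }\Sigma\,\mathbb Z\otimes_RI\simeq\tau_{\ge1}\Gamma\to\Gamma. \tag{5.1}$$
Put $y=\eta_R(b)/b-1\in\pi_0\Gamma^{tG}$. For $q=p^{j-1}$ we obtain
$$b^qy^q=\eta_R(b^q)-b^q=\pm\sigma z_j.$$
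So $y^{p^{j-1}}$ has level at least $w_j+1$, and its term in that level is a unit multiple of $\sigma\bar z_j$.

Suppose that $i$ is minimal with $\sigma\bar z_i=0$. Write $w=w_i$ and $\Gamma'=\tau_{\le w+1}\Gamma$. The exterior algebra on the $\sigma Q^\pi_{w_j}$ with $j<i$ lies in degrees at most
$$(p-1)\sum_{1\le j<i}(2p^j-1)\le w.$$
So the top Postnikov layer of $\Gamma'$ is $J=\Sigma^{w+1}Q^\pi_w$.

By minimality of $i$, the leading terms of the powers $y^m$ with $0\le m<p^{i-1}$ are, up to units, all the nonzero monomials in $y_1,\dots,y_{i-1}$. Their $K_*$-span $V\subset\pi_*\Gamma'^{\,tG}$ is therefore a complement to $\pi_*J^{tG}$. Since $\sigma\bar z_i=0$, we have $y^{p^{i-1}}=0$ in $\pi_*\Gamma'^{\,tG}$. So $V$ contains $\eta_R(b)^m$ for every integer $m$.

As $K_*$ is a graded field, there is a $K$-linear retraction $\kappa:\Gamma'^{\,tG}\to J^{tG}$ which kills $V$. The composite $\kappa\eta_R:K\to J^{tG}$ is zero on homotopy groups. It is a map of left $R^{tG}$-modules, and hence of $\mathbb F_p$-modules, so it is null. Restrict it along $\mathbb Z\to K$, and extend $\mathbb Z$-linearly. We conclude that the composite
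$$\mathbb Z\otimes\mathbb Z\to\Gamma'^{\,hG}\to\Gamma'^{\,tG}\xrightarrow{\ \kappa\ }J^{tG} \tag{5.2}$$
is null.

We now show that (5.2) is nonzero modulo $p$. The class $v_i\in\pi_wI$ has zero Hurewicz image in $H_w(R;\mathbb F_p)$. So its Hurewicz image in $H_w(I;\mathbb F_p)$ is the boundary of some $\tau\in\pi_{w+1}(\mathbb F_p\otimes\mathbb Z)$. By (5.1), $\tau$ maps to $\pm\sigma v_i$ in $\pi_{w+1}(\Gamma'/p)=Q^\pi_w/p$.

This is the top homotopy group of $\Gamma'/p$, so
$$\pi_{w+1}(\Gamma'/p)^{hG}=(Q_w^\pi/p)^G=\pi_{w+1}(J/p)^{hG}.$$
Hence (5.2) sends $\tau$ to the class of $\pm v_i$ in $\hat H^0(G;Q^\pi_w/p)$. This class is nonzero, because $v_i\ne0$ in $Q^\pi_w/p\cong L/p$ and the trace vanishes on $L/p$. This is a contradiction. ∎

**Proof of Theorem B(1)–(3).** Part (1) follows from Propositions 3.2 and 5.3, since $\mathrm{tr}\,r_i=0$.

Let $e_i=\bar z_i$, and let $\nu_i$ be the leading term of $\beta\xi z_i$. These are permanent cycles of levels $w_i$ and $pw_i$. By (L2), (L3) and Lemma 5.2(b), the $E_2$-page is as stated. We prove by induction on $i$ that, with $q=p^{i-1}$,
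$$E_{w_i+1}=\mathbb F_p[b^{\pm q}]\otimes\bigotimes_{j\ge i}\Lambda(e_j)\otimes\mathbb F_p[\nu_j].$$
For $i=1$ this follows from sparseness. By the definition of $z_i$, we have $d_{w_i+1}(b^q)\doteq e_i$. The next page is
$$\mathbb F_p[b^{\pm pq}]\otimes\Lambda\big(e_ib^{(p-1)q}\big)\otimes\mathbb F_p[\nu_i]\otimes\bigotimes_{j>i}\Lambda(e_j)\otimes\mathbb F_p[\nu_j].$$

By Lemma 5.2(a), $\beta\xi z_i$ vanishes in $T^1$, so $\nu_i$ must be hit by a differential. Up to a scalar, the only class on this page with stem $w_i+1$ and level less than $pw_i$ is $e_ib^{(p-1)q}$. So this class survives to $E_{(p-1)w_i+1}$ and hits $\nu_i$ there.

The existence of $z_{i+1}$ shows that $b^{pq}$ survives to $E_{w_{i+1}+1}$. The remaining generators are permanent cycles. The Leibniz rule now determines all differentials before that page. This completes the induction and proves (2).

It follows that $E_\infty=\mathbb F_p$, generated by $1$. The filtration is complete and each bidegree of $E_2$ is finite, so the spectral sequence converges strongly [Bo, Theorem 7.1]. The ring map $\mathbb F_p=\Phi R\to R^{tG}$ is therefore an equivalence. This proves (3). ∎

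## 6. Quotients and the reduction theorem

Since $R$ is cofree, the maps $r_i:Y_i\to R$ are maps of genuine $G$-spectra.

**Lemma 6.1.** There is an $R$-module $R/r_i$ with a finite filtration, starting from $R$, whose quotients are $R\otimes\mathrm{Sym}^j(\Sigma Y_i)$ for $0\le j<p$. Its homotopy is $\pi_*R/(\gamma^ar_i:0\le a<p)$.

Here $\mathrm{Sym}^jY=(Y^{\otimes j})_{h\Sigma_j}$, which is a retract of $Y^{\otimes j}$ for $j<p$.

*Proof.* Write $Y=Y_i$ and $w=w_i$. We work in graded $G$-spectra, with $Y$ in weight one. The free $\mathbb E_\infty$-algebra satisfies $B^s\mathrm{Sym}\,Y=\mathrm{Sym}(\Sigma^sY)$.

We first approximate $\mathrm{Sym}\,Y$ by an $\mathbb E_2$-algebra that maps to $R$. Let $\mathcal A_1=\mathrm{Free}(Y)$. For $2\le j<p$, let $O_j$ be the fiber of $\mathcal A_{j-1}\to\mathrm{Sym}\,Y$ in weight $j$, and put $\mathcal A_j=\mathcal A_{j-1}/\!/O_j$. The induced map $\mathcal A_j\to\mathrm{Sym}\,Y$ is an equivalence in weights at most $j$. Applying (E2) in weight $j$ gives
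$$\Sigma^3O_j\simeq\mathrm{Sym}^j(\Sigma^2Y).$$

Since $\Phi Y$ is an odd sphere, $\Phi O_j=0$. The underlying spectrum of $O_j$ is a wedge of spheres of one odd dimension, whose homology is the free lattice $\mathrm{Sym}^jL$. Hence $O_j$ is a wedge of odd-dimensional free cells. So $r_i$ extends to an $\mathbb E_2$-map $\mathcal A=\mathcal A_{p-1}\to R$, after forgetting the grading.

Next we build a Koszul complex over $\mathcal A$. Let $\mathcal M_0=\mathcal A$. For $1\le j<p$, let $Z_j$ be the weight $j$ part of $\mathcal M_{j-1}$. Let $\mathcal M_j$ be the cofiber of $\mathcal A\otimes Z_j\to\mathcal M_{j-1}$. Then $\mathcal M_j\to\mathbb S$ is an equivalence in weights at most $j$. Applying $\mathbb S\otimes_{\mathcal A}-$ shows that
$$\Sigma Z_j\simeq\mathrm{Sym}^j(\Sigma Y).$$
The underlying spectrum of this is a wedge of $j(w+1)$-spheres with homology $\Lambda^jL$.

The boundary map between successive filtration quotients of $\mathcal M_{p-1}$ is induced by a map $\mathrm{Sym}^j(\Sigma Y)\to\Sigma Y\otimes\mathrm{Sym}^{j-1}(\Sigma Y)$. Nonequivariantly, this is a map between wedges of spheres of the same dimension. So it is determined by a homomorphism $\Lambda^jL\to L\otimes\Lambda^{j-1}L$.

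For $0<s<p$, the weight $s$ part of $\mathcal M_{p-1}$ is zero. Its $j$th filtration quotient has homology only in degree $sw+j$. So the resulting complex
$$0\to\Lambda^sL\to L\otimes\Lambda^{s-1}L\to\dots\to\mathrm{Sym}^sL\to0$$
is exact. By induction on $s$, exactness identifies these homomorphisms with the Koszul differentials, up to automorphisms of the $\Lambda^sL$.

Put $R/r_i=R\otimes_{\mathcal A}\mathcal M_{p-1}$. Since $\Lambda^pL=0$, the first page of its filtration spectral sequence is the whole Koszul complex $\pi_*R\otimes\Lambda L$. The sequence $r_i,\gamma r_i,\dots,\gamma^{p-2}r_i$ is regular, so the lemma follows. ∎

**Proof of Theorem B(4).** Left modules over an $\mathbb E_2$-ring form a monoidal category. Put
$$R\langle n\rangle=\operatorname{colim}_m\ R/r_{n+1}\otimes_R\dots\otimes_RR/r_m .$$
The Künneth spectral sequence gives the stated homotopy groups. The $\mathbb F_p$-module $\Phi(R/r_i)$ has one generator in each degree $2jp^{i-1}$ with $0\le j<p$. This gives the stated geometric fixed points.

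The underlying Borel spectrum of $R\langle0\rangle$ is $\mathbb Z$. We claim that $\Phi R\langle0\rangle\to R\langle0\rangle^{tG}=K$ is injective on homotopy. It suffices to check this on $\Phi M_n$ for each $n$, where $M_n=R/r_1\otimes_R\dots\otimes_RR/r_n$.

The natural map
$$K\otimes_{\mathbb F_p}\Phi M\to(\mathbb Z\otimes_RM)^{tG}$$
is an equivalence for $M=R$ and for $M=G_+\otimes R$. Hence it is an equivalence on the thick subcategory they generate, which contains $M_n$. Also, the map of Borel spectra
$$\mathbb Z\otimes_RM_n\to\mathbb Z\otimes_RR\langle0\rangle\simeq(\mathbb Z\otimes_RM_n)\otimes_{\mathbb Z}(\mathbb Z\otimes_RR\langle n\rangle)$$
has a retraction, obtained by truncating the second factor. So $\Phi M_n\to(\mathbb Z\otimes_RR\langle0\rangle)^{tG}$ is injective on homotopy. This map factors through $R\langle0\rangle^{tG}$, which proves the claim.

Comparing ranks, we see that $\Phi R\langle0\rangle\to K$ is the connective cover. The Tate square now shows that $R\langle0\rangle^G\to\mathbb Z^{hG}$ is also the connective cover. So $R\langle0\rangle$ is the Eilenberg–Mac Lane spectrum of the constant Mackey functor. ∎

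## 7. Lubin–Tate theories

Let $F$ be the $p$-typical formal group law on $\pi_*R$ given by $f:BP\to R$. The pair $(f,\gamma f)$ induces a ring map $BP_*BP\to\pi_*R$. Let $t_i\in\pi_*R$ be the images of the usual generators, with $t_0=1$. Then
$$g(x)={\sum_{i\ge0}}^F\,t_ix^{p^i}$$
is a strict isomorphism $\gamma_*F\to F$.

In $Q_{w_i}$ we have $t_i=(\gamma-1)m_i$. By (4.2), $t_i$ generates $Q^\pi_{w_i}$. Fix $n\ge1$, and put $h=n(p-1)$ and $A=\pi_*R\langle n\rangle$. Then $A$ is polynomial on $h$ generators, and
$$\bar A:=A/(p,\ \gamma a-a: a\in A)=\mathbb F_p[r_1,\dots,r_n]=\mathbb F_p[t_1,\dots,t_n].$$
Over $\bar A$, the series $g$ is an automorphism of $F$ with $g^p=1$. In the endomorphism ring, $g-1$ is the series $\sum^F_{i\ge1}t_ix^{p^i}$.

Over a field of characteristic $p$, the endomorphism ring of a formal group is a domain. So an automorphism $g$ of order $p$ satisfies the cyclotomic equation. Then $p$ is a unit times $(g-1)^{p-1}$, and therefore
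$$\mathrm{ht}[p]=(p-1)\,\mathrm{ht}(g-1). \tag{7.1}$$

Let $k$ be algebraically closed of characteristic $p$. Let $\phi:A\to\bar A\to k$ send $t_1,\dots,t_{n-1}$ to $0$ and $t_n$ to $1$. By (7.1), the formal group law $F_\phi$ has height exactly $h$. Let $\Delta\in A$ be the Jacobian determinant of $v_1,\dots,v_h$ with respect to the polynomial generators of $A$. It is homogeneous.

**Lemma 7.1.** $\phi(\Delta)\ne0$.

*Proof.* Consider the kernel of the derivative of $(v_1,\dots,v_h)$ at $\phi$. It consists of the lifts $\tilde\phi:A\to k[\epsilon]/\epsilon^2$ of $\phi$ with $\tilde\phi(v_j)=\phi(v_j)$ for $j\le h$. It is $G$-stable, because $\gamma v_j\equiv v_j$ modulo $(p,v_1,\dots,v_{j-1})$. A nonzero representation of $G$ in characteristic $p$ has a nonzero fixed vector. So it suffices to show that every such $\tilde\phi$ which factors through $\bar A$ equals $\phi$.

For such a lift, $[p](x)$ is a power series in $x^{p^h}$ with leading coefficient $c\in k^\times$. It commutes with $\delta=g-1$. Since $\delta(x)^{p^h}$ depends only on $\delta$ modulo $\epsilon$, we have
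$$[p](\delta(x))=c\,x^{p^{h+n}}+\cdots.$$
If $j\geq 1$ is least with $\tilde\phi(t_j)\ne0$, then
$$\delta([p](x))=\tilde\phi(t_j)\,c^{p^j}x^{p^{h+j}}+\cdots.$$
So $j=n$ and $\tilde\phi(t_n)\in k$. Hence $\tilde\phi=\phi$. ∎

**Proof of Theorem C(2).** The group $G$ acts on $E$ by $\mathbb E_\infty$-maps, by the Goerss–Hopkins–Miller theorem [GH]. By (7.1), the height of $\mathbb G$ is $h=n(p-1)$ for some $n$. Put $I_h=(p,v_1,\dots,v_{h-1})$. Then $E_*/I_h=k[u^{\pm1}]$ with $|u|=2$. The action of $G$ on this ring is trivial, since $k^\times$ has no $p$-torsion.

By Proposition 3.1(b), it suffices to construct a unital map of Borel spectra $R\to E$. We do this by recovering $E$ as a localization of $E\otimes R\langle n\rangle$. Assume first that $k$ is algebraically closed.

*An invariant point.* Since $E$ is Landweber exact,
$$\mathcal B:=\pi_*(E\otimes R\langle n\rangle)=E_*\otimes_{BP_*}BP_*BP\otimes_{BP_*}A.$$
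This is a quotient ring of $E_*R$, and it is flat over $A$.

After setting $u=1$, a graded $E_*$-algebra map $\mathcal B\to k[u^{\pm1}]$ is a pair $(\psi,\theta)$. Here $\psi:A\to k$ is a ring map and $\theta:F_\psi\to\mathbb G$ is a strict isomorphism. The map is $G$-invariant if $\psi$ factors through $\bar A$ and $\theta$ intertwines the two actions of $G$.

We use the following classical facts [Ra, A2.2]. By Lazard's theorem, $F_\phi\cong\mathbb G$. The ring $\mathrm{End}(\mathbb G)$ is the maximal order of the central division algebra $\mathbb D$ over $\mathbb Q_p$ of invariant $1/h$.

By Skolem–Noether, any two elements of order $p$ in $\mathbb D^\times$ are conjugate. The centralizer of such an element is a central division algebra of degree $n$ over $\mathbb Q_p(\zeta_p)$. Its value group is $\frac1{n(p-1)}$ times that of $\mathbb Q_p$, and so equals the value group of $\mathbb D$. The conjugating element can therefore be chosen to be a unit of the maximal order.

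Thus some isomorphism $F_\phi\cong\mathbb G$ intertwines the actions. We make it strict by rescaling $\phi$, using the grading of $A$. This produces a $G$-invariant map $\mathcal B\to k[u^{\pm1}]$ under which $\Delta$ is nonzero.

*Localization at that point.* Let $\mathcal S\subset E_0R$ be the set of elements with nonzero image in $k$. It is multiplicative and $G$-stable. So localization at $\mathcal S$ lifts to Borel $E\otimes R$-modules. Put
$$M=\mathcal S^{-1}(E\otimes R\langle n\rangle).$$
Then $\pi_*M=\mathcal S^{-1}\mathcal B$ is flat over $A[\Delta^{-1}]$. The ring $A[\Delta^{-1}]/p$ is étale over $\mathbb F_p[v_1,\dots,v_h]$. Hence $p,v_1,\dots,v_{h-1}$ is a regular sequence on $\pi_*M$. Here we may take the $v_j$ from either $A$ or $E_*$, since the two choices agree modulo the preceding terms.

The degree zero part of $\mathcal B[\Delta^{-1}]/I_h$ classifies pairs $(\psi,\theta)$ over $k$-algebras with $\psi(\Delta)$ invertible. Such a $\psi$ satisfies $\psi(v_j)=v_j(\mathbb G)$ for $j\le h$. These equations define an étale $k$-scheme. Over that scheme the strict isomorphisms form a tower of finite étale covers. Indeed, their $p$-typical coefficients are cut out by Lazard's equations
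$$v_h\theta_j^{p^h}-v_h^{p^j}\theta_j=(\text{a polynomial in }\theta_1,\dots,\theta_{j-1});$$
see [Ra, §6.1 and A2.2].

So the degree zero part of $\pi_*M/I_h$ is a local ind-étale $k$-algebra with residue field $k$. It therefore equals $k$. It follows that the unit $E\to M$ is an equivalence modulo $I_h$, and hence a $K(h)$-equivalence. The composite
$$R\to M\to L_{K(h)}M\simeq E$$
is the required unital map.

*General perfect fields.* Let $E'$ be the Lubin–Tate theory of $\mathbb G$ over $\bar k$. The $\mathbb E_\infty$ norm of a class $a\in\pi_0E'$ lies in $\pi_0(E')^{hG}$ and reduces to $\bar a^p\in\bar k$. So $\pi_0(E')^{hG}\to\bar k$ is surjective.

Lift a $k$-basis of $\bar k$ containing $1$, with $1$ lifted to the unit. This gives a map of Borel $E$-modules $\bigoplus E\to E'$, which is an equivalence modulo $I_h$. So $E'\simeq L_{K(h)}\bigoplus E$. Projection to the summand indexed by $1$ is a unital map $E'\to E$. Compose it with $R\to E'$. ∎

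The orientation transports the differentials of Theorem B to every height. The following consequence belongs to the calculation of $E^{hC_p}$ outlined by Hill, Hopkins and Ravenel, which assumed a conjectural description of the action on $E_*$. See the introduction of [OAI] for that history, and for related bounds at $p=3$, $h=6$. The case $n=1$ is due to Hopkins and Miller.

**Corollary 7.2.** Let $E$ be as in Theorem C(2), of height $n(p-1)$. Its Tate spectral sequence is zero from page $2(p-1)(p^n-1)+2$ on. Moreover $\Sigma^{2p^{n+1}}E\simeq E$ as Borel $E$-modules, so $E^{hG}$ is $2p^{n+1}$-periodic.

*Proof.* Choose an orientation $R\to E$. By (7.1), the map $\pi_*R\to k[u^{\pm1}]$ kills $t_1,\dots,t_{n-1}$ and does not kill $t_n$. So $r_n$ maps to a unit of $E_*$. Then $\nu_n$ maps to an invertible permanent cycle, which is a boundary by page $(p-1)w_n+1$. This proves the first claim.

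Put $q=p^n$. The class $b^q$ supports no differential before page $w_{n+1}+1$, so it is a permanent cycle for $E$. The filtration is complete and the spectral sequence degenerates at a finite page. Hence $b^{(p-1)q}$ lifts to $\pi_*(\tau_{\ge0}E)^{tG}$ [Bo, §§5, 7].

Let $\rho$ be the real regular representation of $G$, and put $M=S^{2q\rho-2pq}\otimes\tau_{\ge0}E$. The inclusion $S^{2q}\to S^{2q\rho}$ identifies
$$\pi_0M^{tG}=\pi_{2(p-1)q}(\tau_{\ge0}E)^{tG}.$$
Since $M$ is connective, our class lifts to $\pi_0M^{hG}$. Its underlying class in $\pi_0M\cong E_0$ is a unit modulo traces. Traces lie in the maximal ideal, so this class is a unit. Thus $S^{2q\rho}\otimes E\simeq\Sigma^{2pq}E$. Finally, the norm of $u^q$ gives $S^{2q\rho}\otimes E\simeq E$. ∎
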